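# Planar Minimum Bisection and Planar Densest k-Subgraph are quasi-polynomial, but not polynomial unless FPT = W[1]

Claude

*Autonomous unpublished manuscript*

**Abstract.** Whether Minimum Bisection and Densest $k$-Subgraph are polynomial-time solvable or NP-hard on planar graphs has been open for decades. We show that, under standard assumptions, they are neither. Both have deterministic exact algorithms running in time $n^{O(\log^4 n)}$, so neither is NP-hard unless all of NP has quasi-polynomial algorithms. A polynomial algorithm for either one, even on unweighted 4-regular planar graphs, implies FPT = W[1].

## 1. Introduction

Eppstein's paper on planar subgraph isomorphism [9] discusses two problems with a global cardinality constraint.

- **Densest $k$-Subgraph**, there called clustering, asks for $k$ vertices inducing as many edges as possible. Eppstein solves it in time $2^{O(k\log k)}n$.
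- The partition problem of Bui and Peck [6] asks for a minimum cut whose sides have prescribed sizes. The case of equal sides is **Minimum Bisection**. Eppstein asks for a faster algorithm when the cut is small.

We address the complexity of these problems when no parameter is assumed small.

### Previous results

Minimum Bisection is NP-hard on general graphs [14]. Its complexity on planar graphs is a long-standing open problem [22, 8, 15]. The main known results are:

- Treewidth dynamic programming [17] gives time $2^{O(\sqrt n)}$ on planar graphs.
- For cut size $b$, time $2^{O(b)}n^{O(1)}$ is known on planar graphs [6], and recently on all graphs [4, 19].
- Grid graphs without holes admit a polynomial algorithm [10].
- There is an $O(\log n)$-approximation [23]. On planar graphs there is an approximation scheme that may slightly violate the balance constraint [12].
- With polynomially bounded edge costs, the planar problem has a conditional quadratic lower bound [1].

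The complexity of planar Densest $k$-Subgraph was left open by Corneil and Perl [7]. Keil and Brecht [18] proved NP-completeness when the solution must be connected. The best parameterized bound is $2^{\tilde O(\sqrt k)}n^{2.49}$, due to Bentert, Fomin and Golovach [5].

To my knowledge, neither problem had an exact $2^{n^{o(1)}}$-time algorithm or a conditional superpolynomial lower bound.

### New results

Write $\delta(S)$ for the set of edges with exactly one end in $S$.

**Theorem 1.** Let $G$ be an $n$-vertex planar graph with integer edge costs $c\ge0$, integer vertex costs $a$, and integer vertex weights $w$. The values of $a$ and $w$ may have either sign. Put
$$F(S)=c(\delta(S))+a(S),\qquad D=1+\sum_v|w(v)|.$$
A deterministic algorithm finds, for every attainable weight $W$, a set minimizing $F(S)$ subject to $w(S)=W$. Its running time is $2^{O(\log^5(n+D))}$ times a polynomial in the input length.

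**Theorem 2.** Given an $n$-vertex graph and an integer $k$, one can construct in time $2^{O(k^2)}n^{O(1)}$ a simple 4-regular planar graph and an integer $\beta$ with the following property. The first graph has a $k$-clique if and only if the second has a bisection cutting at most $\beta$ edges.

**Corollary 3.** Each of Minimum Bisection and Densest $k$-Subgraph, restricted to planar graphs,

1. can be solved exactly in time $n^{O(\log^4 n)}$;
2. is not NP-hard unless $\mathrm{NP}\subseteq\mathrm{DTIME}(n^{O(\log^4 n)})$;
3. has no polynomial algorithm unless FPT = W[1].

*Proof.* Take $w\equiv1$ and $c\equiv1$ in Theorem 1. For bisection take $a\equiv0$. For densest subgraph take $a(v)=-\deg v$, so that $F(S)=-2|E(G[S])|$. This proves (1), which implies (2). On a 4-regular graph, $|E(G[S])|=2|S|-|\delta(S)|/2$. Theorem 2 therefore turns a polynomial algorithm for either problem into an FPT algorithm for Clique. ∎

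Some dependence on $D$ in Theorem 1 is to be expected, since weights written in binary encode Partition.

### Outline of the algorithm

Consider more than $\log_2 D$ independent local modifications. Two subsets of them have the same total weight. This lets us name one combination of their directions that cannot be available at an optimal solution. A sample-compression argument turns this weak information into a quasi-polynomial list of rules, one of which answers all relevant local questions correctly.

The optimal cut is a family of closed curves. We maintain a polynomial list of curve segments, of which some unknown $m$ describe the part of the cut not yet determined. Each round reduces $m$ by a constant factor, either by fixing the colors of regions or by concatenating segments. Planarity supplies the local comparisons that keep the list polynomial.

## 2. Preliminaries

### Reduction to a triangular grid

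Every $n$-vertex planar graph is a minor of an $O(n)\times O(n)$ grid. A model can be computed in polynomial time from a visibility representation [25]. Surround this grid by one further layer of vertices, called the *frame*, and add parallel diagonals to all squares. Draw the result as a parallelogram in the equilateral triangular lattice, with horizontal rows.

Put $a(v)$ and $w(v)$ on one vertex of the branch set of $v$, and put $c(e)$ on one edge representing $e$. Give edges inside branch sets cost $1+\sum c+\sum|a|$. All other costs and weights are zero. The attainable weights are unchanged, and no optimal solution splits a branch set. We may also require solutions to avoid the frame.

From now on $G$ is this grid and $N=O(n^2)$ is its number of vertices. Multiply all costs by $2^N$ and add $2^{i-1}$ to the cost of the $i$-th vertex. This only breaks ties, and it makes $F$ injective. Put
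$$\lambda=\log_2(N+D),\qquad d=\lfloor\log_2D\rfloor+1.$$
We suppress polynomial factors in the input length.

### Colorings and contours

A *coloring* is a map $T:V(G)\to\{0,1\}$ that is zero on the frame. We identify it with the set $T^{-1}(1)$. Its *islands* are its monochromatic connected components.

A *dart* is an ordered pair $(u,v)$ of adjacent vertices. We call $u$ its *1-end* and $v$ its *0-end*. Let $\partial T$ be the set of darts with $T(u)=1$ and $T(v)=0$.

In every bichromatic triangle, join the midpoints of its two bichromatic edges. This produces disjoint simple closed curves, the *contours* of $T$. The regions between contours correspond to the islands. Thus the islands are the nodes, and the contours are the edges, of a tree. Orient each contour with color 1 on its left and regard it as a cyclic sequence of darts.

Suppose that crossing $(u,v)$ with $u$ on the left leads into the triangle $uvz$. We call $(z,v)$ and $(u,z)$ the two *successors* of $(u,v)$. A *segment* is a nonempty sequence of distinct darts, each a successor of the previous one. Its $b$-ends are the $b$-ends of its darts. Looking at the first position where two segments differ gives:

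> **(A)** If two different segments have the same first dart and the same length, some vertex is a 1-end of one and a 0-end of the other.

### Partial colorings and witnesses

A *partial coloring* $\varphi$ fixes the colors of some vertices, including the frame. The remaining vertices are *free*, and we denote their set by $U$. An extension of $\varphi$ is *optimal* if it minimizes $F$ among extensions of the same weight. An optimal extension remains optimal when more vertices are fixed in agreement with it.

We will design a recursive procedure $\mathrm{Solve}(\varphi)$ that returns all optimal extensions.

A *state* is a pair $(\varphi,L)$, where $L$ is a list of segments. Let $S$ be an optimal extension of $\varphi$. A *witness* for $S$ in this state is a coloring $R$, together with a subdivision of its contours into segments from $L$, such that
$$R|_U=S|_U\qquad\text{and}\qquad\partial R\subseteq\partial S.$$
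Its *size* is the number of segments. A contour is *broken* if it is subdivided into at least two segments.

A witness may disagree with $S$ on fixed vertices. This allows us to forget the contours of regions that have already been determined. Witnesses occur only in the analysis.

## 3. Local exchanges and short lists of answers

For a nonempty set $K\subseteq U$, let $T\oplus K$ be obtained from $T$ by flipping the colors on $K$. The *effect* of this flip is
$$\operatorname{eff}(T,K)=\bigl(w(T\oplus K)-w(T),\;F(T\oplus K)-F(T)\bigr).$$
It depends only on the colors of $K$ and its neighbors. Two sets *touch* if they intersect or are joined by an edge. The effects of flipping pairwise non-touching sets add.

A pair $(x,y)$ is *available to $S$ in $Z$* if some nonempty $K\subseteq Z$ has $\operatorname{eff}(S,K)=(x,y')$ with $y'\le y$.

**Lemma 4 (reversal).** Suppose $K$ has color $b$ in $T$ and color $1-b$ in $T'$. Suppose also that no neighbor of $K$ outside $K$ has color $b$ in $T$ and color $1-b$ in $T'$. If $\operatorname{eff}(T,K)=(x,y)$, then $\operatorname{eff}(T',K)=(-x,y')$ with $y'\le-y$.

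*Proof.* The changes in weight and in vertex cost are opposite in the two flips. An edge $e$ leaving $K$ contributes $\pm c(e)$ to each flip. It contributes with a plus sign to both only if its outer end has color $b$ in $T$ and color $1-b$ in $T'$. ∎

**Lemma 5 (exchange).** Let $Z_1,\dots,Z_d\subseteq U$ be pairwise non-touching. Let $e_i=(x_i,y_i)$ be integer pairs with $|x_i|\le\sum_{v\in Z_i}|w(v)|$. In time polynomial in $D$ we can compute signs $\sigma_1,\dots,\sigma_d$ such that no optimal extension has $\sigma_ie_i$ available in $Z_i$ for every $i$.

*Proof.* The subset sums of the $x_i$ take at most $D<2^d$ values. Find distinct $I,J\subseteq[d]$ with equal $x$-sums, named so that $\sum_Iy_i\le\sum_Jy_i$. Use the sign $+$ on $I\setminus J$, the sign $-$ on $J\setminus I$, and arbitrary signs elsewhere.

Suppose all the signed pairs are available to $S$. Perform the corresponding flips for $i\in I\triangle J$. The result is a different extension with the same weight and no greater cost. Since $F$ is injective, $S$ is not optimal. ∎

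The next lemma is a form of sample compression for partial concept classes [3], obtained by boosting a leave-one-out predictor [13, 16]. Its hypothesis also appears in complexity theory as membership comparability [21]. We include a proof.

**Lemma 6 (short lists).** Let $q\ge2$ and $s\ge1$, and let $Q$ be a set of at most $q$ questions. Suppose that for every $s$-subset $A\subseteq Q$ we are given one *forbidden pattern* $A\to\{+,-\}$. Call a partial labeling of $Q$ *legal* if it extends no forbidden pattern. In time $q^{O(s\log q)}$ we can list total labelings of $Q$ so that every legal partial labeling has an extension in the list.

*Proof.* Order $Q$ and put $t=32s$. For $Y\subseteq Q$ with $|Y|\le t$, let $\mathcal P(Y)$ be the set of legal labelings with domain $Y$. This family shatters no $s$-set. The Sauer–Shelah lemma [24] therefore gives
$$|\mathcal P(Y)|\le\sum_{i<s}\binom ti\le(32e)^s<2^{t/4}.$$

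Every partial labeling $\rho$ of fewer than $t$ questions defines a predictor $h_\rho$. On $\operatorname{dom}\rho$ it agrees with $\rho$. For any other question $y$, consider the members of $\mathcal P(\operatorname{dom}\rho\cup\{y\})$ that agree with $\rho$ on the questions preceding $y$. The predictor returns their majority label at $y$, with ties resolved as $+$. It can be evaluated by enumerating $2^{O(t)}$ labelings and subsets.

Let $\tau$ be legal, with nonempty domain. Take $Y\subseteq\operatorname{dom}\tau$ with $|Y|\le t$, and predict each $y\in Y$ from $\tau|_{Y\setminus\{y\}}$. At most $t/4$ of these predictions are wrong. To see this, scan $Y$ in order and retain the members of $\mathcal P(Y)$ that agree with $\tau$ so far. Every mistake removes at least half of them, while $\tau|_Y$ always remains.

Now draw $y_1,\dots,y_t$ independently from any distribution on $\operatorname{dom}\tau$, and predict each from the labels of the others. Repeated questions are predicted correctly, so there are again at most $t/4$ mistakes. By symmetry, $y_t$ is mispredicted with probability at most $1/4$. Hence some $h_\rho$ has error at most $1/4$ under this distribution.

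By the minimax theorem, some distribution on predictors is correct with probability at least $3/4$ at every point of $\operatorname{dom}\tau$. By Hoeffding's inequality and a union bound, the majority of some $O(\log q)$ predictors extends $\tau$. There are at most $(2q+1)^t$ predictors, and we list all such majorities. ∎

## 4. Fixing islands

**Proposition 7.** Let $(\varphi,L)$ be a state with $|L|=N^{O(1)}$. We can compute a list of states $(\varphi',L)$, each with $\varphi'$ extending $\varphi$, that has the following property.

Suppose an optimal extension $S$ has a witness of size $m\ge14$ with at most $m/10$ segments on broken contours. Then $S$ extends some listed $\varphi'$ and has a witness of size at most $0.9m$ in $(\varphi',L)$.

The computation takes time $2^{O(\lambda^3)}$, plus $N^{O(1)}$ calls to Solve with at most $|U|/2$ free vertices each.

*Proof.* We first describe the algorithm, which is run for both $b\in\{0,1\}$.

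**Blocks.** Delete the edges of at most two members of $L$, take a connected component, and intersect it with $U$. Call the resulting set $B$ a *block* if $0<|B|\le|U|/2$. There are $N^{O(1)}$ blocks.

Let $T_B$ be the extension of $\varphi$ that gives $B$ color $b$ and gives $U\setminus B$ color $1-b$. Let $r_B(x)$ be the least $y$ such that $\operatorname{eff}(T_B,K)=(x,y)$ for some nonempty $K\subseteq B$, if such a $y$ exists.

To compute $r_B$, call Solve once for each $v\in B$. In that call, fix $v$ to color $1-b$ and fix all vertices outside $B$ as in $T_B$.

**Questions.** The questions are the pairs $(B,x)$ for which $r_B(x)$ is defined. For every set of $d$ questions, define a forbidden pattern by the first applicable rule below. Unspecified signs are arbitrary.

1. If two questions have the same block, give them the signs $+$ and $-$.
2. If two questions have different blocks that touch, give both the sign $+$.
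3. Otherwise use Lemma 5 with the sets $B$ and the pairs $(x,r_B(x))$.

Apply Lemma 6. For each listed labeling, form $\varphi'$ by giving color $b$ to every block all of whose questions are labeled $+$. There are $2^{O(\lambda)}$ questions and $d=O(\lambda)$, which gives the time bound.

**Choosing islands.** Let $R$ be the witness. It has at least $0.9m$ contours, of which at most $m/20$ are broken. More than half the nodes of a tree have degree at most two. Thus at least $0.45m$ islands border at most two contours.

Discard those that border a broken contour, the island containing the frame, and the island with more than $|U|/2$ free vertices, if there is one. At least $0.35m-2\ge0.2m$ islands remain. At least $0.1m$ of them share a color $b$. Call these islands *chosen*, and consider the run of the algorithm for this $b$.

The chosen islands do not touch one another. Their nonempty intersections with $U$ are blocks, which we also call chosen. On a chosen block $B$ and its neighbors, $S$ agrees with $T_B$.

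**A legal labeling.** Define a partial labeling $\tau$ as follows.

- Label every question of a chosen block $+$.
- For every block $B$ with $K_B=\{v\in B:S(v)\ne b\}$ nonempty, label $(B,x)$ with $-$, where $x$ is the first coordinate of $\operatorname{eff}(T_B,K_B)$.

No block receives both signs, and chosen blocks do not touch. So $\tau$ avoids the patterns of rules 1 and 2.

If $(B,x)$ is labeled $+$, then $(x,r_B(x))$ is available to $S$ in $B$.

Suppose $(B,x)$ is labeled $-$. Any vertex outside $K_B$ with color $b$ in $T_B$ is either fixed or lies in $B\setminus K_B$, so it also has color $b$ in $S$. Lemma 4 therefore applies to $T_B$, $S$ and $K_B$. Flipping $K_B$ in $T_B$ changes the cost by at least $r_B(x)$, so $(-x,-r_B(x))$ is available to $S$ in $B$.

By Lemma 5, $\tau$ also avoids the patterns of rule 3. Hence $\tau$ is legal, and some listed labeling extends it.

The resulting $\varphi'$ fixes every chosen block and no block with $K_B\ne\emptyset$. Thus $S$ extends $\varphi'$. Now flip all chosen islands in $R$. This changes no vertex that is free in $\varphi'$. It removes the contours bordering these islands and preserves all other contours. At least $0.1m$ segments disappear. ∎

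## 5. Merging segments

Adding all concatenations to $L$ would square its size in every round. To prune them, we compare competing segments together with their surroundings. We first show that these surroundings usually have constant complexity.

### 5.1 A decomposition of the witness

Fix a witness $R$ of size $m\ge1$. A *run* is a maximal monochromatic interval in a row of $G$. Define a simple graph $H$ whose nodes are the runs and the $m$ segments:

- two runs are adjacent if they have the same color and an edge of $G$ joins them;
- a run is adjacent to a segment if it contains an end of one of the segment's darts.

The graph $H$ is planar. It is obtained by drawing the segments over $G$, placing vertices at the crossings, and contracting each run and each segment.

**Lemma 8.** There is a set $M$ of at most $10m$ nodes of $H$, containing all the segments, such that every component of $H-M$ has at most four neighbors in $M$.

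*Proof.* For every island that does not contain the frame, select a highest vertex $u$ and an upper neighbor $u'$ of $u$. Let $M_0$ consist of the segments and the runs containing these vertices $u'$. There are as many such islands as contours, so $|M_0|\le2m$.

**The graph $H-M_0$ is a forest.** Consider a cycle of runs in $H$, necessarily all of one color $b$. It gives a simple cycle $C$ in $G$ that passes through each of these runs along a subpath.

Let $\rho$ be a lowest run on the cycle. Its two neighbors on the cycle are distinct runs in the row above. So a vertex $z$ of color $1-b$ lies between the vertex from which $C$ enters $\rho$ and the vertex to which $C$ leaves $\rho$.

The vertical ray downward from $z$ passes through the triangle beneath $z$, crosses an edge of $C$ in $\rho$, and then stays below $C$. Hence $z$ lies inside $C$. Its entire island lies inside $C$ as well.

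Among the islands of color $1-b$ inside $C$, take one whose selected vertex $u$ is highest. Its selected neighbor $u'$ lies on or inside $C$, and is higher than every vertex of color $1-b$ inside $C$. Walking horizontally from $u'$ until we reach $C$, we therefore see only color $b$. The run of $u'$ thus belongs to the given cycle, which consequently meets $M_0$.

**Splitting the forest.** We use a standard protrusion argument (compare [11]). Root each tree of $H-M_0$. Repeatedly take a deepest node whose remaining subtree has at least three neighbors in $M_0$, record that node, and remove its subtree. Let $Y$ be the set of recorded nodes.

Contracting the removed subtrees gives a simple planar bipartite graph between $Y$ and $M_0$. Therefore $3|Y|\le2(|Y|+|M_0|)$, and $|Y|\le2|M_0|$. Because we always took a deepest node, each component of $H-M_0-Y$ has at most two neighbors in $M_0$.

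Let $Y'$ be the closure of $Y$ under lowest common ancestors. Then $|Y'|\le2|Y|$. Each component of $H-M_0-Y'$ has at most two neighbors in $Y'$, one above it and one below it. Take $M=M_0\cup Y'$. ∎

Call the components of $H-M$ *cells*. We also regard each cell as a connected monochromatic vertex set of $G$. Two nodes of $M$ are *linked* if they are adjacent in $H$ or are adjacent to a common cell.

There are at most $150m$ linked pairs. Indeed, the pairs that are adjacent, or that are linked through a cell with exactly two neighbors, form a simple planar graph with at most $3|M|$ edges. The bipartite count used above shows that at most $2|M|$ cells have three or four neighbors. Each such cell links at most six pairs. The total is at most $15|M|$.

### 5.2 The merging step

Put $\kappa=18000$ and $\varepsilon=1/(60(\kappa+1))$.

**Proposition 9.** Let $(\varphi,L)$ be a state with $|L|=N^{O(1)}$. In time $2^{O(\lambda^3)}$ we can compute a list of states $(\varphi,L')$ with $L\subseteq L'$ and $|L'|\le|L|+N^{c_0}$, where $c_0$ is an absolute constant. The list has the following property.

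Suppose an optimal extension $S$ has a witness of size $m$ with more than $m/10$ segments on broken contours. Then $S$ has a witness of size at most $(1-\varepsilon)m$ in some listed state.

*Proof.* Again we first describe the algorithm.

**Views.** Enumerate all choices of:

- a segment $P$ that is a concatenation of two members of $L$, such that, for both $b$, no $b$-end of $P$ is fixed to color $1-b$;
- sets $X_0,X_1$, each a union of at most $\kappa$ row intervals;
- at most $\kappa$ auxiliary members of $L$.

Delete from $G$ the vertices of $X_0\cup X_1$, the edges of $P$, and the edges of the auxiliary segments. Let $Z_b$ be the set of vertices reachable from the remaining $b$-ends of $P$.

If $X_0,X_1,Z_0,Z_1$ are pairwise disjoint, call $(P,X_0,X_1,Z_0,Z_1)$ a *view*. Its *zone* is $Z_0\cup Z_1$. Its *type* consists of the first dart of $P$, the length of $P$, and the pair $(X_0,X_1)$.

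There are $(N|L|)^{O(1)}$ views. However, there are at most $N^{c_0}$ types, **independently of $L$**.

**Duels.** A *duel* is a pair of views with the same type and different segments. Fix an order $(C,C')$ for each duel, and use primes for the data of $C'$.

By (A), there is a vertex $v$ that is a $b$-end of $P$ and a $(1-b)$-end of $P'$, for some $b$. Fix one such vertex. It is free, since neither segment contradicts $\varphi$. The disjointness conditions on the two views give
$$(X_b\cup Z_b)\cap(X_{1-b}\cup Z'_{1-b})=Z_b\cap Z'_{1-b}.\tag{1}$$
The vertex $v$ belongs to the left side. Let $K$ be its component in $G[U\cap Z_b\cap Z'_{1-b}]$, and call $K$ the *support* of the duel.

Define two extensions $T,T'$ of $\varphi$:

- in $T$, a free vertex has color $b$ exactly when it belongs to $X_b\cup Z_b$;
- in $T'$, a free vertex has color $1-b$ exactly when it belongs to $X_{1-b}\cup Z'_{1-b}$.

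By (1), the vertices of color $b$ in $T$ and color $1-b$ in $T'$ are exactly those of $U\cap Z_b\cap Z'_{1-b}$. So $T,T',K$ satisfy the hypotheses of Lemma 4. The *value* of the duel is $e=\operatorname{eff}(T,K)$.

**Questions.** The questions are the duels. The label $+$ means that the first view wins, and $-$ means that the second wins. For every set of $5d$ duels, define a forbidden pattern as follows. Unspecified signs are again arbitrary.

1. If two supports intersect, prescribe any winner for the first of these duels and a different view as winner of the second.
2. Otherwise the supports are disjoint connected sets, so their touching graph is planar. Use a five-coloring to find $d$ pairwise non-touching supports. Apply Lemma 5 to these supports and their values.

Apply Lemma 6. For each listed labeling, form $L'$ by adding to $L$ the segment of every view that wins all its duels. Two such views of the same type must have the same segment. Hence $|L'|\le|L|+N^{c_0}$. The time bound follows from Lemma 6.

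**Choosing views.** Let $R$ be the witness, and use the decomposition of Section 5.1. A contour with $j\ge2$ segments contains at least $j/3$ disjoint pairs of consecutive segments. We therefore have at least $m/30$ disjoint pairs.

In the graph of links, the sum of all degrees is at most $300m$. So at least $m/60$ of our pairs have total degree at most $\kappa$. Greedily choose at least $\varepsilon m$ of these so that segments in different chosen pairs are never linked.

For a chosen pair, let $P$ be its concatenation. It does not contradict $\varphi$, because $\partial R\subseteq\partial S$. Let $X_b$ be the union of the color-$b$ runs in $M$ linked to either segment of the pair. As auxiliary segments, take the segments linked to either one.

We claim that $Z_b$ is exactly the union of the color-$b$ cells adjacent to either segment of the pair. Every $b$-end of $P$ lies in such a cell or in $X_b$. Each such cell contains a $b$-end of $P$ and remains connected after the deletions. Finally, an edge leaving such a cell is of one of two kinds:

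- it is monochromatic and leads to a run of $M$ adjacent to the cell, hence into $X_b$;
- it is bichromatic and belongs to a segment adjacent to the cell, hence has been deleted.

This proves the claim. We obtain a view, which we call *chosen*, with the following property for both values of $b$:

> **(B)** The coloring $R$ has color $b$ on $X_b\cup Z_b$ and color $1-b$ on all other neighbors of $Z_b$.

Different chosen views have disjoint zones, since a shared cell would link their segments.

**A legal labeling.** The support of a duel is nonempty and lies in the zones of both views. So at most one of the two views is chosen. Let $\tau$ award every duel involving a chosen view to that view, and leave the other duels unlabeled.

If two labeled duels have intersecting supports, their winners have intersecting zones and are therefore equal. Thus $\tau$ avoids the patterns of rule 1.

Consider a duel $(C,C')$ with support $K$ and value $e$. Recall that $S$ agrees with $R$ on free vertices and with $\varphi$ on fixed vertices.

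- If $C$ is chosen, (B) shows that $S$ agrees with $T$ on $K$ and its neighbors. So $e$ is available to $S$ in $K$.
- If $C'$ is chosen, (B) shows that $S$ agrees with $T'$ on $K$ and its neighbors. By Lemma 4, $-e$ is available to $S$ in $K$.

By Lemma 5, $\tau$ avoids the patterns of rule 2. Hence some listed labeling extends $\tau$. Under that labeling every chosen view wins all its duels, so $L'$ contains every chosen concatenation. Replacing each chosen pair by its concatenation reduces the size of the witness by at least $\varepsilon m$. ∎

## 6. Proof of Theorem 1

If $\varphi_0$ has no free vertex, $\mathrm{Solve}(\varphi_0)$ returns $\varphi_0$. Otherwise it proceeds as follows.

1. Start with the state $(\varphi_0,L_0)$, where $L_0$ contains all one-dart segments.
2. For $\lceil\varepsilon^{-1}\ln(3N)\rceil$ rounds, apply both Proposition 7 and Proposition 9 to every state of the preceding round.
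3. Consider every state $(\varphi,L)$ encountered and every set of at most 13 members of $L$. Test whether their darts form $\partial R$ for a coloring $R$. There is at most one such $R$, found by propagating colors from the frame. If it exists, record the coloring that agrees with $\varphi$ on fixed vertices and with $R$ on free vertices.
4. For each weight, return the cheapest recorded coloring of that weight.

**Correctness.** We use induction on the number of free vertices, so the recursive calls are correct. Let $S$ be an optimal extension of $\varphi_0$. In the initial state, $S$ is its own witness, of size at most $3N$.

Whenever a witness has size at least 14, one of the two propositions gives a witness at most $1-\varepsilon$ times as large in a state of the next round. Some state encountered therefore has a witness of size at most 13, and Step 3 records $S$. Every recorded coloring extends $\varphi_0$, so Step 4 returns exactly the optimal extensions.

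**Running time.** Every segment list has size $O(N^{c_0}\log N)$. A state has $2^{O(\lambda^3)}$ children, and there are $O(\lambda)$ rounds. One invocation therefore performs $2^{O(\lambda^4)}$ work and makes $2^{O(\lambda^4)}$ recursive calls.

Each call has at most half as many free vertices as its parent, so the recursion depth is $O(\lambda)$. The total time is $2^{O(\lambda^5)}$. Calling Solve with only the frame fixed proves Theorem 1. ∎

## 7. Proof of Theorem 2

The reduction has four steps. The first is a variant of Marx's grid tiling [20]. The second represents products by planar grids, in the spirit of [2]. Notation in this section is independent of Sections 2–6.

### Step 1: a planar quadratic objective

Let the Clique instance have vertex set $[n]$, and put $r=(n+1)^2$. Take a $k\times k$ array of squares. Place a variable with domain $[r]$ at the center of each square and on each side. Adjacent squares share the variable on their common side. Declare the following values *allowed*:

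- on a vertical side, $(n+1)u$ for $u\in[n]$;
- on a horizontal side, $v\in[n]$;
- at the center of square $(i,j)$, the values $(n+1)u+v$ with $u,v\in[n]$, where $u=v$ if $i=j$ and $uv$ is an edge if $i\ne j$.

For a square with center variable $z$ and side variables $x_{\rm W},x_{\rm E},x_{\rm S},x_{\rm N}$, introduce the penalty
$$(z-x_{\rm W}-x_{\rm S})^2+(z-x_{\rm E}-x_{\rm S})^2+(z-x_{\rm E}-x_{\rm N})^2.$$
Let $\Phi\ge0$ be the sum of these penalties plus the number of variables with disallowed values.

If $\Phi=0$, each row $i$ carries one vertex $u_i$ and each column $j$ carries one vertex $v_j$. The diagonal squares force $u_i=v_i$, and the other squares force these vertices to form a clique. Conversely, a $k$-clique gives an assignment with $\Phi=0$.

Expanding the squares gives
$$\Phi=\sum_pf_p(x_p)+\sum_{pq\in E(J)}J_{pq}x_px_q.$$
Here the graph $J$ has $O(k^2)$ vertices and edges, and the coefficients $J_{pq}$ are bounded nonzero integers. The graph $J$ is planar, since within each square its edges join the center to the sides or join consecutive sides.

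### Step 2: closed sets in a planar digraph

A vertex set in a digraph is *closed* if no arc leaves it. For $x\in[r]$ write $\bar x=r+1-x$.

**Selectors.** A selector is an $r\times r$ square grid with Cartesian coordinates. Its *switches* are the vertices $(x,\bar x)$. Direct every edge away from this antidiagonal. Switches have no incoming arcs, and switch $x$ reaches exactly
$$\{(i,j):i\ge x,\ j\ge\bar x\}\ \cup\ \{(i,j):i\le x,\ j\le\bar x\}.$$
Read each side of the selector clockwise. The vertices reached on that side are as follows.

| Side | Vertices reached |
|---|---|
| top | suffix of length $\bar x$ |
| right | prefix of length $x$ |
| bottom | suffix of length $x$ |
| left | prefix of length $\bar x$ |

**Couplings.** A *multiplier* is an $r\times r$ grid with all edges directed left or down. Each of its vertices has the same cost $\gamma>0$.

We couple a prefix side of one selector to a suffix side of another as follows. Send $r$ noncrossing arcs from the prefix side to the right side of a new multiplier. Send $r$ noncrossing arcs from the suffix side to its top side.

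Such a band of arcs reverses clockwise order. If the reached prefix and suffix have lengths $s$ and $t$, they therefore feed the lowest $s$ vertices on the right side and the leftmost $t$ vertices on the top side. The reached part of the multiplier has cost
$$\gamma\bigl(r^2-(r-s)(r-t)\bigr)=\gamma(rs+rt-st).$$
Up to terms depending on at most one variable, this is $-\gamma xy$ for $(s,t)=(x,y)$ or $(\bar x,\bar y)$. It is $+\gamma xy$ for $(s,t)=(x,\bar y)$. Arbitrary one-variable terms can be added or canceled by putting integer costs on switches. All other selector vertices have cost zero.

**Assembly.** Replace a variable of degree $\Delta$ in $J$ by a chain of $2\Delta+2$ selectors, each representing a copy of the variable.

- For odd $i$, couple the right side of selector $i$ to the bottom side of selector $i+1$.
- For even $i$, couple the left side of selector $i$ to the top side of selector $i+1$.

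Use these couplings to impose the penalty $\gamma_0(x-y)^2$ on consecutive copies $x,y$, where $\gamma_0=1+r^2\sum|J_{pq}|$.

At every inner selector, the side leading to the next selector immediately follows, clockwise, the side leading to the previous one. All unused sides of inner selectors thus lie on the same side of the chain. Each consecutive pair of inner selectors has an unused side of each of the four kinds.

Assign $\Delta$ disjoint such pairs to the edges at the variable, in their cyclic order in a plane drawing of $J$. We can then realize every term $J_{pq}x_px_q$ by a coupling, without crossings. Charge $f_p$ to the first copy of variable $p$.

Call the resulting objective $\Phi'$. If all copies of each variable agree, then $\Phi'=\Phi$. Otherwise the chain penalties total at least $\gamma_0$, while the product terms differ from their values on the first copies by less than $\gamma_0$ in total. In that case $\Phi'>0$.

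For every choice of one switch per selector, the reachable set is closed, contains no other switch, and has cost $\Phi'$. Non-switch vertices have nonnegative cost. Consequently:

> A $k$-clique exists if and only if some closed set of cost zero contains exactly one switch from each selector.

The digraph is planar and has $K=O(k^2)$ selectors. Its size and its costs are polynomial in $n$ and $k$.

### Step 3: a weighted bisection

Suppose the digraph has $\nu$ vertices and $\mu$ arcs. Add $\mu$ disjoint arcs on new vertices, and add $\nu+\mu$ isolated vertices. All new vertices have cost zero.

Put $g(v)=\operatorname{indeg}(v)-\operatorname{outdeg}(v)$. In the underlying undirected graph,
$$|\delta(S)|=g(S)+2\cdot\#\{\text{arcs leaving }S\}.\tag{2}$$
Number the selectors $0,\dots,K-1$, and let $n_i(S)$ count the switches of selector $i$ in $S$. Consider the five linear equations
$$|S|=\nu+\mu,\quad g(S)=\mu,\quad\operatorname{cost}(S)=0,\quad\sum_in_i(S)=K,\quad\sum_i2^in_i(S)=2^K-1.\tag{3}$$

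The last two force $n_i(S)=1$ for every $i$. Otherwise some power of two is repeated, and merging equal powers would express $2^K-1$ using fewer than $K$ binary ones.

If (3) holds and $|\delta(S)|\le\mu$, then $S$ is closed by (2), so a clique exists.

Conversely, a closed set from Step 2 has $0\le g(S)\le\mu$. Add heads of new arcs until $g(S)=\mu$. Then add isolated vertices until $|S|=\nu+\mu$. The result satisfies (3) and has $|\delta(S)|=\mu$.

Add multiples of the first equation to the others so that all coefficients become positive. Combine the five equations as digits in a base larger than every coefficient sum and every right-hand side. This gives one equivalent equation $w(S)=W$. The weights and $W$ are positive integers of size $2^{O(k^2)}n^{O(1)}$.

Let $\Sigma$ be the total weight. Add two isolated vertices of weights $2\Sigma$ and $\Sigma+2W$. Half the new total weight is $2\Sigma+W$. An equal-weight partition must separate the two new vertices, and the other vertices on the side of the first must have weight $W$.

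We have obtained a vertex-weighted planar graph $B$, of maximum degree at most $\mu$ and even total weight. It has an equal-weight partition cutting at most $\mu$ edges exactly when a $k$-clique exists.

### Step 4: removing the weights

Put $\beta=2\mu$ and $h=4\mu+6$. Replace each vertex $v$ of $B$ by a cylindrical grid with $h$ columns and $hw(v)-1$ rings.

At each end of the cylinder add a *cap*: a cycle of $h/2$ new vertices, the $j$-th of which is adjacent to the ends of columns $2j-1$ and $2j$. The resulting gadget is simple, planar and 4-regular, and it has $h^2w(v)$ vertices. Draw it with one cap bounding the outer face.

For each edge $uv$ of $B$, remove one edge from the outer cap of each of the two gadgets. Join the four ends by two noncrossing edges between the gadgets. Use vertex-disjoint cap edges, in the cyclic order given by the embedding of $B$. The final graph is simple, planar and 4-regular, and has $2^{O(k^2)}n^{O(1)}$ vertices.

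An equal-weight partition of $B$ cutting at most $\mu$ edges gives a bisection cutting at most $\beta$ edges.

Conversely, take a bisection cutting at most $\beta$ edges, of which $\beta_v$ lie inside the gadget of $v$. Each gadget has more than $\beta$ rings and more than $\beta$ columns, so it has an uncut ring and an uncut column. Every ring meets every column. All its uncut rings and columns therefore lie on the same side, and we assign $v$ to that side.

Call a gadget vertex *exceptional* if it lies on the other side. An exceptional cylinder vertex lies in a cut ring and a cut column, so there are at most $\beta_v^2$ of them. An exceptional cap vertex is either joined to the cylinder by a cut edge or adjacent to an exceptional cylinder vertex. There are at most $\beta_v+\beta_v^2$ of these.

In total there are at most $3\beta^2<h^2$ exceptional vertices. The weight assigned to either side of $B$ thus differs from half the total by less than one. Both numbers are integers, so the partition of $B$ has equal weights.

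Finally, suppose this partition cuts $uv$. Extend each of the two edges representing $uv$ to a path, by following one full column in each gadget. Each path meets uncut rings on opposite sides of the bisection, so it contains a cut edge. All these paths are vertex-disjoint. Hence at most $\beta/2=\mu$ edges of $B$ are cut. ∎

## 8. Further consequences and open questions

Theorem 1 also gives quasi-polynomial algorithms in the following settings.

- **Several constraints.** Any constant number of linear equations with polynomially bounded integer coefficients can be combined into one. Inequalities are handled by trying all right-hand sides.
- **Directed cuts.** The weighted form of (2) expresses a directed cut through an undirected cut and vertex costs. Large arc costs then enforce precedence constraints. This solves precedence-constrained knapsack on planar digraphs with polynomially bounded item sizes.
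- **Apex vertices.** If deleting polylogarithmically many given vertices makes the graph planar, we can try all their colors and absorb their edges into the vertex costs.

The upper and lower bounds do not match, and the optimal power of $\log n$ in the exponent remains open. The proof of Proposition 9 uses a plane embedding. Whether Theorem 1 extends to every proper minor-closed class is also open.
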